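\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}\def\W{\mathbb W}
\def\d{{\rm d}}\def\e{{\rm e}}\def\i{{\rm i}}\def\Tr{{\rm Tr}}\def\wind{{\rm wind}}
\def\<{\langle}\def\>{\rangle}\def\L{\mathscr L}\def\EE{\mathscr E}\def\K{\mathscr K}
\def\fn{\mathsf n}\def\fg{\mathsf g}\def\fe{\mathsf e}\def\fs{\mathsf s}
\def\fj{\mathsf j}\def\fa{\mathsf a}\def\fJ{\mathsf J}\def\vv{\varepsilon}

\title{\bf Lower Bound in Andreev's Law for One-Dimensional Bose Gases and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
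By combining an operator Lipschitz estimate with a Bismut type formula for the Feynman--Kac measure, the lower bound in Andreev's $k^{3/2}$ law of sound damping is derived from the Schr\"odinger dynamics of the one-dimensional Bose gas. The bound concerns the mean width of the sound peak. It holds for Gevrey repulsive potentials of finite range and any strength, at every positive temperature and for all chemical potentials outside a discrete set. It has the predicted exponent and the predicted thermodynamic prefactor, up to an explicit numerical constant. As applications, the dynamical exponent is at most $3/2$, and the Green--Kubo integral of the sound mode reaches the order $t^{1/3}$. No weak coupling limit is taken and nothing is assumed about time correlations.
\end{abstract}

\section{Introduction}

Andreev's law, proposed in \cite{An} in 1980, says that sound with small wave number $k$ in a one-dimensional fluid is damped at the rate
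\begin{equation}\label{AL}
{\rm const}\cdot\Big|1+\frac\rho c\,\frac{\partial c}{\partial\rho}\Big|\sqrt{\frac T\rho}\;|k|^{3/2},
\end{equation}
and not at the Navier--Stokes rate $k^2$. Here $\rho$ is the density, $T$ the temperature and $c$ the speed of sound, in units with $\hbar=m=k_B=1$. The law has been studied for quantum liquids in \cite{Sa,ABG} and identified with Kardar--Parisi--Zhang (KPZ) scaling in \cite{vB,KL,Sp}; see \cite{X1,X2} for recent work on Bose gases. These derivations rely on effective equations or on uncontrolled approximations.

On the other hand, rigorous superdiffusive bounds are known for stochastic dynamics, see \cite{LQSY} and, for the exact exponent, \cite{BS,BQS}. For Hamiltonian dynamics, Prosen \cite{Pr} bounded diffusion constants from below by using quadratically extensive conserved quantities. The closest work to ours is that of Doyon \cite{Do}. He tests the current against quadratic functions of the conserved fields, and finds that the dynamical exponent is at most $3/2$, provided that time dependent three-point functions cluster in a suitable way. This hypothesis has not been verified for the Bose gas. In this paper we prove the lower bound in \eqref{AL} for the interacting Bose gas without such a hypothesis.

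To formulate the problem, we first describe the model. Let $\T_L=\R/L\Z$, $L\ge2$. On the bosonic Fock space $\mathscr F$ over $L^2(\T_L)$, let $N$ be the particle number and
$$H=\frac12\sum_ip_i^2+\sum_{i<j}U(x_{ij}),\qquad G=\sum_ip_i,\qquad p_i=-\i\partial_{x_i},$$
where $x_{ij}\in[-L/2,L/2)$ represents $x_i-x_j$. For $\beta=1/T>0$, $\mu\in\R$ and $z=\e^{\beta\mu}$, write
$$Z_L=\Tr\,\e^{-\beta(H-\mu N)},\qquad \<A\>=Z_L^{-1}\Tr\big(A\e^{-\beta(H-\mu N)}\big),\qquad A(t)=\e^{\i tH}A\e^{-\i tH}.$$
With $\{A,B\}=AB+BA$, the fields of density, momentum, energy, stress and energy current are
\begin{align*}
\fn(\varphi)&=\sum_i\varphi(x_i),\qquad \fg(\varphi)=\frac12\sum_i\{\varphi(x_i),p_i\},\\
\fe(\varphi)&=\frac12\sum_ip_i\varphi(x_i)p_i+\frac12\sum_{i\ne j}\varphi(x_i)U(x_{ij}),\\
\fs(\varphi)&=\sum_i\Big(p_i\varphi(x_i)p_i-\frac14\varphi''(x_i)\Big)-\sum_{i<j}U'(x_{ij})\int_{x_j}^{x_i}\varphi,\\
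\fj(\varphi)&=\frac14\sum_ip_i\{\varphi(x_i),p_i\}p_i+\frac14\sum_{i\ne j}\Big\{p_i,\ \varphi(x_i)U(x_{ij})-U'(x_{ij})\int_{x_j}^{x_i}\varphi\Big\}.
\end{align*}
The integrals run over the shorter arc. These operators act on the space $\mathscr D$ of smooth vectors with finitely many particles, where a direct calculation gives
\begin{equation}\label{CL}
\i[H,\fn(\varphi)]=\fg(\varphi'),\qquad \i[H,\fg(\varphi)]=\fs(\varphi'),\qquad \i[H,\fe(\varphi)]=\fj(\varphi').
\end{equation}
For a linear combination $O$ of the five fields and $k\in\frac{2\pi}L\Z$, put $O_k=L^{-1/2}O(\e^{\i kx})$.

For the potentials considered below, the pressure $P=\lim_L(\beta L)^{-1}\log Z_L$ exists and is analytic. The gradient of $\beta P$ in the variables $(\beta\mu,-\beta)$ is the pair $(\rho,\vv)$ of particle and energy densities. If the Hessian of $\beta P$ is non-singular, then $(\rho,\vv)$ are local coordinates, and we set
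\begin{equation}\label{TH}
h=\frac{\vv+P}\rho,\qquad \partial=\partial_\rho+h\partial_\vv,\qquad c=\sqrt{\partial P},\qquad \Lambda=1+\frac\rho c\,\partial c.
\end{equation}
Thus $\partial$ is the derivative in $\rho$ at constant entropy per particle. By the chain rule,
\begin{equation}\label{HS}
{\rm Hess}(\beta P)\,(P_\rho,P_\vv)=\nabla_{(\beta\mu,-\beta)}P=T\rho\,(1,h).
\end{equation}
As $\beta P$ is convex, the scalar product of \eqref{HS} with $(P_\rho,P_\vv)$ shows that $\partial P>0$.

\begin{defn}
(1) The state $(\beta,\mu)$ is called \emph{regular} if ${\rm Hess}(\beta P)$ is non-singular and $\Lambda\ne0$.

(2) In a regular state, the right-moving \emph{sound mode} and its current in the moving frame are
$$\fa=\frac{P_\rho\fn+c\,\fg+P_\vv\fe}{\sqrt{2T\rho c^2}},\qquad \fJ=\frac{P_\rho\fg+c\,\fs+P_\vv\fj}{\sqrt{2T\rho c^2}}-c\,\fa.$$

(3) The \emph{sound peak} is the positive measure $\sigma_k$ with $\<\fa_k^*(t)\fa_k\>=\int\e^{-\i\omega t}\sigma_k(\d\omega)$. Its \emph{width} is
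$$\Gamma_L(k)=\int_\R|\omega-ck|\,\sigma_k(\d\omega),\qquad k\ne0.$$
\end{defn}

The field $\fa$ is the usual normal mode of the linearized Euler equations, see \cite{Sp}. The mass of $\sigma_k$ tends to $1$ when $L\to\infty$ and then $k\to0$. Normal damping means a Lorentzian peak of width $k^2$, cut off at a microscopic frequency, and would give $\Gamma_L(k)=O(k^2\log|k|^{-1})$. Our goal is to bound $\Gamma_L(k)$ from below by \eqref{AL}.

Section 2 states the results. Section 3 provides an inequality for widths and the required estimates on equal time correlations. Section 4 puts them together.

\section{Main results}

The potential is supposed to satisfy the following condition.

\begin{enumerate}
\item[{\bf (H)}] $U\in C_c^\infty((-1,1))$ is even and non-negative, $U(0)>0$, and $U$ is of Gevrey class: there is $C>0$ such that $\|U^{(m)}\|_\infty\le(m+2)^{C(m+1)}$ for all $m\ge0$.
\end{enumerate}
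By scaling, the range $1$ may be replaced by any finite range.

\subsection{Width of the sound peak}

Let $\K=\K_{L,K}=(0,K]\cap\frac{2\pi}L\Z$.

\begin{thm}\label{T1} Assume {\bf (H)} and let $(\beta,\mu)$ be regular.
\begin{enumerate}
\item[$(1)$] For all sufficiently small $K>0$,
$$\liminf_{L\to\infty}\frac1{|\K|}\sum_{k\in\K}\Gamma_L(k)\ge\frac{|\Lambda|}{36}\sqrt{\frac T\rho}\;K^{3/2}.$$
\item[$(2)$] Let $\alpha\in(0,\frac12)$. If $K>0$ is small enough, then for all large $L$ at least $\alpha|\K|$ of the wave numbers $k\in\K$ satisfy
\begin{equation}\label{PW}
\Gamma_L(k)\ge\frac{(1-2\alpha)^2}{200}\,|\Lambda|\sqrt{\frac T\rho}\;K^{3/2}.
\end{equation}
\end{enumerate}
\end{thm}

\paragraph{Remark 2.1.} The line shape predicted by KPZ scaling has tails $|\omega-ck|^{-7/3}$, see \cite{PS,X2}. Its first moment is finite, so Theorem \ref{T1} is expected to be sharp up to the numerical constant. We prove neither the matching upper bound nor convergence to this shape. Note also that the theorem concerns the mode $\fa$ rather than the density alone, and the first absolute moment rather than the width at half height.

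As in \cite{Do}, the source of the bound is the static correlation between $\fJ$ and the square of $\fa$. To use it, one has to control the time evolution of a nonlinear function of $\fa$. We take the cosine of a single wave packet. The width is a Dirichlet form in the time variable, so a Lipschitz function cannot increase it, except for a commutator error of lower order. In this way only the two-point time correlation enters.

\medskip
To state the applications, let
$$D_L(k,t)=\frac1{k^2t}\,{\rm Re}\Big(\<\fa_k^*\fa_k\>-\e^{\i ckt}\<\fa_k^*(t)\fa_k\>\Big)=\int_0^t\Big(1-\frac st\Big){\rm Re}\big(\e^{\i cks}\<\fJ_k^*(s)\fJ_k\>\big)\d s.$$
The second equality is due to \eqref{CL}. This is the Green--Kubo integral of the sound mode, which would be bounded under normal damping.

\begin{cor}\label{C1} Assume {\bf (H)} and let $(\beta,\mu)$ be regular.
\begin{enumerate}
\item[$(1)$] Let $\mathfrak z>0$. If $k^2D_L(k,t)\le Ck^{\mathfrak z}$ for all $t\ge1$, $0<k\le1$ and large $L$, then $\mathfrak z\le\frac32$.
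\item[$(2)$] We have
$$\limsup_{t\to\infty}\,t^{-1/3}\limsup_{L\to\infty}\sup_{0<k\le1}D_L(k,t)\ge10^{-3}\Big(\frac{\Lambda^2T}\rho\Big)^{2/3}.$$
\end{enumerate}
\end{cor}

\subsection{Regular states}

The next result shows that few states are excluded above.

\begin{thm}\label{T2} Assume {\bf (H)}. Then $P$ exists and is real analytic in $(\beta,z)\in(0,\infty)\times[0,\infty)$. For any $\beta>0$ and $\mu_0\in\R$, the state $(\beta,\mu)$ is regular for all but finitely many $\mu\le\mu_0$.
\end{thm}

Absence of phase transitions for classes of one-dimensional quantum gases goes back to Suhov \cite{Su1,Su2}, and the theory at small $z$ to Ginibre \cite{Gi}. We need bounds at all densities, for observables containing momenta and with explicit dependence on their number. So a direct proof is included.

\paragraph{Example 2.1.} For any $g>0$, {\bf (H)} holds for $U(x)=g\exp[-(1-4x^2)^{-1}]1_{\{|x|<1/2\}}$. At any fixed temperature $\Lambda\to2$ as $\mu\to-\infty$, see Subsection 4.4.

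\section{Preparations}

We begin with the only estimate involving the dynamics, and then study the Gibbs state. Below, $C$ and $\gamma$ are positive constants which may change from line to line. They do not depend on $L$, and are locally uniform in $(\beta,\mu)$.

\subsection{An inequality for widths}

Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the Hilbert--Schmidt scalar product and norm, and put $\Omega=Z_L^{-1/2}\e^{-\beta(H-\mu N)/2}$. Matrix elements refer to a joint eigenbasis of $N,G,H$. This basis lies in $\mathscr D$, and $E_l,\Omega_l$ denote the eigenvalues of $H,\Omega$. The unitary group
$$\e^{\i t\L}X:=\e^{\i t(H-cG)}X\e^{-\i t(H-cG)}$$
on Hilbert--Schmidt operators fixes $\Omega$. Define
\begin{equation}\label{DF}
\EE(X)=(X,|\L|X)=\frac1\pi\int_0^\infty\|\e^{\i t\L}X-X\|^2\,\frac{\d t}{t^2}.
\end{equation}
Since $[G,\fa_k]=k\fa_k$, it follows from \eqref{CL} that
\begin{equation}\label{LA}
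\Gamma_L(k)=\EE(\fa_k\Omega),\qquad \L\fa_k\Omega=k\,\fJ_k\Omega.
\end{equation}

Let $B:\mathscr D\to\mathscr D$ be symmetric and commute with $N$. It need not be essentially self-adjoint. However, $B\oplus(-B)$ has equal deficiency indices, and hence a self-adjoint extension on $\mathscr F\oplus\mathscr F$. We fix such an extension, denote it again by $B$, and extend all other operators by zero. This defines $\cos B$ and does not change the powers of $B$ on $\mathscr D$.

\begin{prp}\label{P1} Let $B\Omega$ and $X$ be in the domain of $\L$, and let $\delta:=\beta\|[H,B]\Omega\|<\infty$. Then
$$\big|\big((\cos B)\Omega,\L X\big)\big|\le\big(\EE(B\Omega)^{1/2}+2\delta\big)\EE(X)^{1/2}+2\big(\|\L B\Omega\|+2\delta\big)\|\L X\|.$$
\end{prp}

\begin{proof}
Within a sector of fixed $N$ we have $|\Omega_l-\Omega_m|\le\frac\beta2|E_l-E_m|(\Omega_l+\Omega_m)$. Thus $\|B\Omega-\Omega B\|\le\delta$, where $\Omega B:=(B\Omega)^*$. Let $B_t=\e^{\i t(H-cG)}B\e^{-\i t(H-cG)}$. Left multiplication by $B_t$ and right multiplication by $B$ are strongly commuting self-adjoint operators, and $\Omega$ is in both domains. Their joint spectral measure gives the standard estimate (cf.\ \cite{BSo})
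$$\|(\cos B_t)\Omega-\Omega\cos B\|\le\|B_t\Omega-\Omega B\|.$$
Using it at the times $t$ and $0$, we see that $Y=(\cos B)\Omega$ satisfies
\begin{equation}\label{LP}
\|\e^{\i t\L}Y-Y\|\le\|\e^{\i t\L}B\Omega-B\Omega\|+2\delta.
\end{equation}
Let $m(x)=\frac1\pi\int_1^\infty|\e^{\i tx}-1|^2t^{-2}\d t$. Then $0\le|x|-m(x)\le|x|(1\wedge|x|)$. So the Cauchy--Schwarz inequality yields
$$|(Y,\L X)|\le(Y,m(\L)Y)^{1/2}\EE(X)^{1/2}+\|(1\wedge|\L|)Y\|\,\|\L X\|.$$
By \eqref{DF}, \eqref{LP} and Minkowski's inequality, $(Y,m(\L)Y)^{1/2}\le\EE(B\Omega)^{1/2}+2\delta$. Since $1\wedge x^2\le4\int_0^1|\e^{\i tx}-1|^2\d t$, \eqref{LP} also gives $\|(1\wedge|\L|)Y\|\le2(\|\L B\Omega\|+2\delta)$.
\end{proof}

\subsection{Renewal structure of the Feynman--Kac measure}

Let $\W_{x,y}$ be the Brownian bridge measure on paths $[0,\beta]\to\T_L$ from $x$ to $y$, with the heat kernel as its total mass. By the Feynman--Kac formula \cite{Gi}, $Z_L$ is the mass of
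$$\nu_L(\d w)=\sum_{N\ge0}\frac{z^N}{N!}\sum_{\pi\in S_N}\int_{\T_L^N}\d x\prod_{i=1}^N\W_{x_i,x_{\pi(i)}}(\d w_i)\,\e^{-V(w)},\qquad V(w)=\sum_{i<j}\int_0^\beta U(w_i-w_j)\d t.$$
Let $\E$ be the expectation under $\nu_L/Z_L$. Denote by $\Delta_i$ and $d_i$ the displacement and the diameter of the lift of $w_i$ to $\R$, and set
$$\wind(w)=\frac1L\sum_i\Delta_i\in\Z,\qquad M(w)=\sum_i(1+d_i)^2\ge N.$$

Write $L=nb$ with an integer $n\ge2$ and $b\in[1,2]$. The interval $[jb,(j+1)b]$ is called \emph{cell} $j$. It is \emph{vacant} if no path meets it. A \emph{block} is a maximal arc of non-vacant cells, possibly the whole circle. Paths in different blocks do not interact.

Let $Z(m)$ be the mass of the analogous measure for paths in $(b,mb)\subset\R$. This is the Dirichlet partition function of that interval; we put $Z(0)=Z(1)=1$. Let $Z^\circ(m)$ be the contribution of configurations for which none of the cells $1,\dots,m-1$ is vacant. The measure factorizes at a vacant cell, so that
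\begin{equation}\label{RN}
Z(m)=\sum_{j=1}^mZ^\circ(j)Z(m-j),\qquad Z(m+m')\ge Z(m)Z(m').
\end{equation}
Hence $f:=\lim_m\frac1m\log Z(m)\ge0$ exists and $Z(m)\le\e^{fm}$. The Dirichlet partition function increases with the interval, so $f/b$ does not depend on $b$. We write $f=\beta Pb$ and
$$q(m)=\e^{-fm}Z^\circ(m),\qquad v(m)=\e^{-fm}Z(m)\le1.$$
In this subsection the constants are uniform for $b\in[1,2]$ and for $(\beta,z)$ in compact subsets of $(0,\infty)\times[0,\infty)$.

\begin{prp}\label{P2} Assume {\bf (H)}. Then $f\le C$ and the following hold.
\begin{enumerate}
\item[$(1)$] $q(m)\le C\e^{-\gamma m}$, $\sum_{m\ge1}q(m)=1$ and $|v(m)-v_\infty|\le C\e^{-\gamma m}$, where $v_\infty^{-1}=\sum_mmq(m)$.
\item[$(2)$] $Z_L=\e^{\beta PL}(1+O(\e^{-\gamma L}))$. In particular, $P$ is the pressure.
\item[$(3)$] Let $M_j$ be the part of $M$ coming from the block which contains cell $j$, with $M_j=0$ if this cell is vacant. Then $\E\,\e^{\gamma M_j}\le C$.
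\end{enumerate}
\end{prp}

The proof rests on two lemmas.

\begin{lem}\label{L1} There are $\eta,A>0$ such that
$$\nu_L(\e^{\eta M})\le\e^{CL},\qquad \nu_L(M>AL)\le\e^{-L},\qquad \nu_L(\wind\ne0,\ M\le AL)\le2\e^{-\gamma L}Z_L.$$
In particular, $f\le C$.
\end{lem}

\begin{proof}
Since $U\ge0$ and $U$ is positive near $0$, counting pairs in short arcs gives $V\ge\gamma N^2/L-CN$. For small $\eta$, the Gaussian tail of the maximum of a Brownian bridge shows that $\int\e^{\eta(1+d)^2}\d\W_{x,y}$ is at most $C$ times the heat kernel at time $2\beta$. The $N$-particle partition function of free bosons at inverse temperature $2\beta$ is at most $2^N\prod_k(1-\frac12\e^{-\beta k^2})^{-1}\le2^N\e^{CL}$. Therefore
$$\nu_L(\e^{\eta M})\le\sum_N\e^{CL+CN-\gamma N^2/L}\le\e^{C'L}.$$
Markov's inequality gives the second estimate. Also $Z(m)\le Z_{mb}\le\e^{Cm}$ for $m\ge2$, so that $f\le C$.

Fix $N\ge1$ and let $\nu_{L,N}$ be the $N$-particle part of $\nu_L$. Adding the function $ty/\beta$ to all paths leaves $V$ unchanged. Hence
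$$\nu_{L,N}\big(\e^{-yL\,\wind/\beta-Ny^2/(2\beta)}\big)=z^N\Tr_N\big(\e^{-\beta H}\e^{\i yG}\big)\le\nu_{L,N}(1).$$
The choices $y=\pm L/N$ give $\nu_{L,N}(\wind\ne0)\le2\e^{-L^2/(2\beta N)}\nu_{L,N}(1)$. It remains to sum over $N\le AL$.
\end{proof}

The next proof is an insertion argument in the spirit of Kesten's pattern theorem \cite{Ke}. It also uses the path switching of Karlin and McGregor \cite{KM}.

\begin{lem}\label{L2} Let $\mathscr A_n$ be the set of configurations on $\T_{nb}$ such that $\wind=0$ and none of the cells $1,\dots,n-1$ is vacant. Then $\nu_{nb}(\mathscr A_n)\le C\e^{(f-\gamma)n}$.
\end{lem}

\begin{proof}
By Lemma \ref{L1}, we may take $n$ large and replace $\mathscr A_n$ by $\mathscr A'_n=\mathscr A_n\cap\{M\le2An\}$.

(a) Fix an integer $R\ge8A$. Call an endpoint $y$ of a cell \emph{good} if all paths through $y$ have diameter at most $R$, and at most $3R^2$ paths start in $[y-R,y+R]$. The first condition fails at no more than $\sum_{d_i>R}(1+d_i)\le M/R$ points. The second fails at no more than $(2R+1)N/(3R^2)\le M/R$ points. So at least $n/2$ points are good. By a fixed rule, select a set $Y(w)$ of $n_1=\lfloor n/(50R)\rfloor$ good points which are at least $20R$ cells away from each other and from cell $0$.

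(b) Fix a set $S$ of $s$ points. We transform each $w\in\mathscr A_n'$ with $S\subset Y(w)$ in two steps.

Let $y\in S$. The signed number of paths which start and end on opposite sides of $y$ equals $\wind(w)=0$. Pair those going right with those going left, in the order of their starting points. The two paths of a pair stay in $[y-R,y+R]$ and must meet. Exchange their tails at the first meeting time. For prescribed pairs this operation is injective and preserves $\nu_{nb}$: the free measure is preserved by the strong Markov property, and $V$ depends only on the unordered positions. By goodness, the pairs can be prescribed in at most $C$ ways at each $y$.

After this has been done at all $y\in S$, every path starts and ends in the same arc of $\T_{nb}\setminus S$, and leaves it by at most $R$. Now insert $2R+3$ new cells at each $y\in S$. Every arc moves together with its paths, and cell $0$ stays fixed. This map is injective and preserves the free measure. At least one cell in each inserted group is vacant. So interaction terms are only deleted, and $V$ does not increase because $U\ge0$.

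Let $n'=n+(2R+3)s$, and let $\mathscr B_S$ be the set of resulting configurations on $\T_{n'b}$. We have shown that
$$\nu_{nb}\big(w\in\mathscr A_n':\ S\subset Y(w)\big)\le C^s\nu_{n'b}(\mathscr B_S).$$

(c) Apart from cell $0$, the vacant cells of a configuration in $\mathscr B_S$ lie in $s$ zones of $4R+5$ cells around the inserted groups. Each zone contains a vacant cell, and the distances between zones exceed their length. Thus the configuration determines $S$ up to $(4R+5)^s$ choices. The configurations on $\T_{n'b}$ with a vacant cell have mass at most $n'Z(n')$. Summing over $S$, we obtain
$$\binom{n_1}s\nu_{nb}(\mathscr A_n')\le C^sn'\e^{fn'}\le C_1^s\,n\,\e^{fn}$$
for a constant $C_1\ge1$. Take $s=\lfloor n_1/(2C_1)\rfloor$. Since $\binom{n_1}s\ge(n_1/s)^s$, this gives $\nu_{nb}(\mathscr A_n')\le2^{-s}n\e^{fn}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
(1) For $m\ge2$ we have $Z^\circ(m)\le\nu_{mb}(\mathscr A_m)$, so $q(m)\le C\e^{-\gamma m}$. Put $\hat q(t)=\sum q(m)t^m$. By \eqref{RN}, $\sum v(m)t^m=(1-\hat q(t))^{-1}$. This series has radius of convergence $1$, while $\hat q$ has a larger one. Hence $\hat q(1)=1$. Since $q(1)=\e^{-f}\ge\e^{-C}$, the function $(1-\hat q(t))/(1-t)$ has no zero in the closed unit disc. The probability sequences obeying these two bounds form a compact set. So this function is bounded away from zero on a larger disc, uniformly in the parameters. Cauchy's estimate now gives the bound on $v(m)-v_\infty$.

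(2) Decompose according to the last vacant cell at or before cell $0$ and the next vacant cell. The configurations having a vacant cell then have mass
$$\e^{fn}\sum_{m=1}^nmq(m)v(n-m)=\e^{fn}(1+O(\e^{-\gamma n})).$$
By Lemmas \ref{L1} and \ref{L2}, the others have mass at most $C\e^{-\gamma n}(\e^{fn}+Z_L)$. This proves (2).

(3) For $t\in(0,1)$, the same decomposition, H\"older's inequality and Lemma \ref{L1} yield
$$\E\,\e^{t\eta M_j}\le C\sum_{m\ge1}m\,\e^{-fm}\big(\e^{(f-\gamma)m}\big)^{1-t}\e^{tCm}.$$
Here the configurations without vacant cells are included in the term $m=n$. The sum is finite for small $t$.
\end{proof}

\subsection{A Bismut type formula and cumulant estimates}

For operators $A_1,\dots,A_r$, define the cumulant
$$\kappa(A_1,\dots,A_r)=\sum_{\mathscr P}(-1)^{|\mathscr P|-1}(|\mathscr P|-1)!\prod_{I\in\mathscr P}\Big\<\prod_{l\in I}A_l\Big\>.$$
The sum runs over partitions of $\{1,\dots,r\}$, and operators are multiplied in increasing order of the index.

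\begin{prp}\label{P3} Assume {\bf (H)}. Let $O_1,\dots,O_r\in\{\fn,\fg,\fe,\fs,\fj\}$, and let $k_l\in\frac{2\pi}L\Z$ satisfy $|k_l|\le K\le1$. Then $\kappa_{\bf k}:=\kappa(O_1(\e^{\i k_1x}),\dots,O_r(\e^{\i k_rx}))$ vanishes unless $\sum k_l=0$. If $\sum k_l=0$, then
$$|\kappa_{\bf k}|\le(2r)^{Cr}L,\qquad|\kappa_{\bf k}-\kappa_{\bf 0}|\le(2r)^{Cr}KL,$$
where $C$ does not depend on $r$.
\end{prp}

To prove this, we replace the momentum operators by random weights. As in Bismut's formula \cite{Bi}, a displacement of the starting point is absorbed by a shift of the path. Call a test function \emph{local} if it is supported in an arc of length $4$ and obeys a Gevrey bound as in {\bf (H)} with a fixed constant.

\begin{lem}\label{L3} Let $A=O_1(\varphi_1)\cdots O_r(\varphi_r)$ with local $\varphi_l$. For $\xi\in\R^N$, put $w_i^\xi(t)=w_i(t)+(1-t/\beta)\xi_i$ and
$$\Theta_w(\xi)=\exp\Big[\sum_i\frac{2\xi_i\Delta_i-\xi_i^2}{2\beta}-V(w^\xi)+V(w)\Big],\qquad F_A(w)=A_y\Theta_w(y-w(0))\big|_{y=w(0)},$$
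where $A_y$ is $A$ acting in the variable $y$.
\begin{enumerate}
\item[$(1)$] $\<A\>=\E F_A$ and $\E|F_A|^4\le(2r)^{Cr}$.
\item[$(2)$] Let $I',I''$ be arcs of cells separated on both sides by at least $d$ cells. Suppose that the closed $1$-neighbourhood of each ${\rm supp}\,\varphi_l$ lies in one of them, and let $A',A''$ be the corresponding ordered subproducts. Then $|\<A\>-\<A'\>\<A''\>|\le(2r)^{Cr}\e^{-\gamma d}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $w_i\mapsto w_i^\xi$ sends $\exp[(2\xi_i\Delta_i-\xi_i^2)/(2\beta)]\W_{x_i,x_i'}$ to $\W_{x_i+\xi_i,x_i'}$. So the smooth kernel of $\e^{-\beta H}$ on $\T_L^N$ satisfies
$$\e^{-\beta H}(x+\xi,x')=\int\Theta_w(\xi)\,\e^{-V(w)}\prod_i\W_{x_i,x_i'}(\d w_i).$$
Apply $A$ in the first variable, symmetrize, and integrate over the diagonal. This proves $\<A\>=\E F_A$ sector by sector. The bound below justifies the summation over $N$.

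Only particles starting within distance $1$ of the supports occur in $A$, and for small $\xi$ the function $\Theta_w$ is a product over blocks. Hence $F_A$ depends only on the blocks which meet the $1$-neighbourhoods of the supports. Their contribution $M_A$ to $M$ is at most a sum of $Cr$ of the variables $M_j$.

A derivative of $\log\Theta_w$ of order $m$ in these particles, taken at $0$, is bounded by $(m+2)^{C(m+1)}M_A$. Each $O_l(\varphi_l)$ is a sum of at most $CM_A^2$ terms, which have order at most $3$ and Gevrey coefficients. Expand $F_A$ by the product rule. There are at most $3r$ differentiations, and each acts on one of at most $4r+1$ factors. Thus $|F_A|\le(2r)^{Cr}(1+M_A)^{5r}$. Proposition \ref{P2}(3) gives the moment bound.

(2) By (1) we may assume that $d$ is large. Let $E'$ be the event that, on each side of $I'$, one of the $\lfloor d/3\rfloor$ adjacent cells is vacant. Define $E''$ in the same way. The block containing cell $j$ has at most $2M_j$ cells, so both events fail with probability at most $C\e^{-\gamma d}$. On $E'\cap E''$ we have $F_A=F_{A'}F_{A''}$.

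On $E'$, let $i'<j'$ be the vacant cells outside $I'$ which are nearest to it on the two sides. Let $\phi'(i',j')$ be $\e^{-f(j'-i')}$ times the integral of $F_{A'}$ over the configurations between these cells which have this property. Define $\phi''$ likewise, with the cells numbered so that $j'<i''$. Factorization at vacant cells gives
\begin{align*}
\E[F_{A'};E']&=\frac{\e^{fn}}{Z_L}\sum\phi'(i',j')\,v(n+i'-j'),\\
\E[F_A;E'\cap E'']&=\frac{\e^{fn}}{Z_L}\sum\phi'(i',j')\,\phi''(i'',j'')\,v(i''-j')\,v(n+i'-j'').
\end{align*}
Every argument of $v$ is at least $d/3$. By Proposition \ref{P2}, each factor $v$ equals $v_\infty(1+O(\e^{-\gamma d}))$, and $\e^{fn}/Z_L=1+O(\e^{-\gamma d})$. Therefore
$$\big|\E[F_A;E'\cap E'']-\E[F_{A'};E']\,\E[F_{A''};E'']\big|\le C\e^{-\gamma d}\,\E|F_{A'}|\,\E|F_{A''}|.$$
The restrictions to $E'$ and $E''$ are removed by (1) and the Cauchy--Schwarz inequality.
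\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
The first assertion is due to translation invariance. Take a Gevrey partition of unity $\chi_j=\chi(\cdot/b-j)$ with ${\rm supp}\,\chi\subset(-1,1)$, and write
$$\e^{\i kx}=\sum_j\e^{\i kjb}\varphi_{j,k}(x),\qquad\varphi_{j,k}(x)=\chi_j(x)\e^{\i k(x-jb)}.$$
Both $\varphi_{j,k}$ and $(\varphi_{j,k}-\chi_j)/K$ are local when $|k|\le K$.

Consider local functions $\varphi_l$ centred at $j_lb$, and let $\ell$ be the length of the shortest arc containing all these centres. The two largest gaps between consecutive centres are at least $\ell/r$, and they split the factors into two groups. The cumulant would vanish if all moments factorized between these groups. So Lemma \ref{L3} yields
$$|\kappa(O_1(\varphi_1),\dots,O_r(\varphi_r))|\le(2r)^{Cr}\e^{-\gamma\ell/r}.$$
For fixed $j_1$, the sum of $(1+\ell)\e^{-\gamma\ell/r}$ over $j_2,\dots,j_r$ is at most $(2r)^{Cr}$. This proves the bound on $\kappa_{\bf k}$. If $\sum k_l=0$, then $|\prod_l\e^{\i k_lj_lb}-1|\le rK\ell$. Replace this product by $1$, and then the functions $\varphi_{j_l,k_l}$ one at a time by $\chi_{j_l}$. This gives the bound on $\kappa_{\bf k}-\kappa_{\bf 0}$.
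\end{proof}

\subsection{The coupling constant}

In this subsection we use the analyticity of $P$. Its proof in Subsection 4.4 depends only on Proposition \ref{P2}.

\begin{prp}\label{P4} Assume {\bf (H)} and let $(\beta,\mu)$ be regular. As $L\to\infty$,
$$\frac{\kappa(\fa(1),\fa(1))}L\to1,\qquad\frac{\kappa(\fa(1),\fJ(1))}L\to0,\qquad\frac{\kappa(\fa(1),\fa(1),\fJ(1))}L\to\lambda:=\Lambda\sqrt{\frac T{2\rho}}.$$
\end{prp}

\begin{proof}
Let $Q=(N,G,H)$ and $\theta=(\beta\mu-\beta u^2/2,\ \beta u,\ -\beta)$ for $u\in\R$. Let $m_L^O$ be $L^{-1}$ times the mean of $O(1)$ in the state proportional to $\e^{\theta\cdot Q}$. The components of $Q$ commute, so the $\theta$-derivatives of $Lm_L^O$ are the cumulants of components of $Q$ with $O(1)$ in this state. We first show that, at $u=0$, $m_L^O$ and its derivatives up to order two converge to those of $m^O$, where
\begin{equation}\label{EU}
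m^\fn=\rho,\quad m^\fg=\rho u,\quad m^\fe=\vv+\tfrac12\rho u^2,\quad m^\fs=P+\rho u^2,\quad m^\fj=u\big(\vv+P+\tfrac12\rho u^2\big).
\end{equation}
Here $\rho,\vv,P$ are evaluated at $(\beta,\mu)$.

(a) Let $u=0$. For $\fn$ and $\fe$, the convergence $m_L^O\to m^O$ follows from the convexity of $\log Z_L$. For $\fg$ and $\fj$, the means vanish by complex conjugation. The Hamiltonian on $\T_{(1+t)L}$ is unitarily equivalent to $\frac12(1+t)^{-2}\sum p_i^2+\sum_{i<j}U((1+t)x_{ij})$ on $\T_L$, whose derivative at $t=0$ is $-\fs(1)$. So the Peierls--Bogoliubov inequality gives
$$\log Z_{(1+t)L}\ge\log Z_L+\beta t\<\fs(1)\>-Ct^2\<H+N^2\>.$$
Take $t=\pm L^{-2}$. By Propositions \ref{P2}(2) and \ref{P3}, we get $|\<\fs(1)\>-PL|\le C$. By Proposition \ref{P3}, the derivatives of $m_L^O$ in $(\beta,\mu)$ of each order are locally bounded, uniformly in $L$. Hence they converge as well.

(b) Let $u_L=2\pi/L$, and let $L\tilde m_L^O$ be the mean of $O(1)|_{p_i\to p_i+u}$ in the state with parameters $(\beta,\mu,0)$. This substitution changes $G,H,\fs(1),\fj(1)$ into
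$$G+uN,\quad H+uG+\tfrac12u^2N,\quad\fs(1)+2uG+u^2N,\quad\fj(1)+u(H+\fs(1))+\tfrac32u^2G+\tfrac12u^3N.$$
By (a), $\tilde m_L^O\to m^O$ with all derivatives. Conjugation by $\exp(\i u\sum x_i)$ shows that $m_L^O=\tilde m_L^O$ for $u\in u_L\Z$ and all $\beta,\mu$. Symmetric difference quotients with step $u_L$ have errors of order $u_L^2$. It therefore suffices to show that the derivatives of $m_L^O$ of order at most four are $O(L^{3/2})$ for $|u|\le u_L$.

The state with parameter $u$ has density $Y/\<Y\>$ with respect to $\<\cdot\>$, where $Y=\e^{\beta uG-\beta u^2N/2}$. Jensen's inequality gives $\<Y\>\ge\gamma$. The function $u\mapsto\<\e^{4\beta uG}\>$ is even and convex. So the same conjugation and Proposition \ref{P2}(2) give
$$\<Y^4\>\le\<\e^{4\beta u_LG}\>=Z_L(\mu+8u_L^2)/Z_L(\mu)\le C.$$
Centre $Q$ and $O(1)$ at their means for $u=0$. By Proposition \ref{P3} and the Cauchy--Schwarz inequality, their joint moments of order $r$ in the tilted state, with at most one factor $O(1)$, are $O(L^{r/2})$. Thus the cumulants of order at most five are $O(L^{5/2})$, as required.

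(c) Let $l=(P_\rho,c,P_\vv)$ be fixed at the given state. Regard ${\bf j}=(m^\fg,m^\fs,m^\fj)$ as a function of ${\bf q}=(m^\fn,m^\fg,m^\fe)$. At $u=0$, its Jacobian has rows $(0,1,0)$, $(P_\rho,0,P_\vv)$ and $(0,h,0)$. So the function $l\cdot({\bf j}-c\,{\bf q})$, with $c$ also fixed, has zero gradient there. By \eqref{HS} and \eqref{EU}, the derivative of ${\bf q}$ in the $\theta$-direction $l$ is $T\rho\,(1,c,h)$. Since $l\cdot(1,c,h)=2c^2$, the first two limits follow.

For the third limit, differentiate ${\bf j}$ twice along the line ${\bf q}=(\rho+t,\ ct,\ \vv+ht)$. With $P''=P_{\rho\rho}+2hP_{\rho\vv}+h^2P_{\vv\vv}$, we find
$${\bf j}''=\Big(0,\ \ P''-\frac{c^2P_\vv}\rho+\frac{2c^2}\rho,\ \ \frac{2c^3}\rho\Big).$$
By \eqref{TH}, $\partial h=c^2/\rho$ and $2c\,\partial c=P''+c^2P_\vv/\rho$. Hence $l\cdot{\bf j}''=2c^3\Lambda/\rho$, and the third limit is $(T\rho)^2(2c^3\Lambda/\rho)(2T\rho c^2)^{-3/2}=\lambda$.
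\end{proof}

\section{Proofs of main results}

Both parts of Theorem \ref{T1} come from one estimate, which is proved first.

\subsection{An estimate for arbitrary sets of wave numbers}

For $S\subset\K$, let $r_S(k)$ be the number of ordered pairs in $S\cup(-S)$ with sum $k$.

\begin{thm}\label{T3} Assume {\bf (H)} and let $(\beta,\mu)$ be regular. There are $C,K_0>0$ such that for any $K\le K_0$, all sufficiently large $L$ and every non-empty $S\subset\K$,
$$\bar\Gamma:=\frac1{|S|}\sum_{k\in S}\Gamma_L(k)\ge\frac{|\lambda|}{4\sqrt\e}\cdot\frac{\sum_{k\in S}k\,r_S(k)}{|S|^{3/2}L^{1/2}}-CK^{7/4}.$$
\end{thm}

\begin{proof}
Let $s=|S|\le KL$ and
$$B=\frac1{\sqrt{2s}}\sum_{k\in S}(\fa_k+\fa_{-k}),\quad X=\frac1{\sqrt s}\sum_{k\in S}\fa_k\Omega,\quad I=\frac1{K\sqrt s}\sum_{k\in S}k\,\fJ_k,\quad\tau=\frac{\sum_{k\in S}k\,r_S(k)}{2Ks^{3/2}L^{1/2}}.$$
Then $\L X=KI\Omega$ by \eqref{LA}, and $\tau\le\sqrt K$. All error terms below are uniform in $S$.

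(a) Take $L$ so large that the three quantities in Proposition \ref{P4} are within $K$ of their limits. By Proposition \ref{P3}, $\<B\>=\<I\>=0$, $\|I\Omega\|\le C$ and
\begin{equation}\label{K1}
\kappa(B,B)=1+O(K),\qquad\kappa(B,I)=O(K),\qquad\kappa(B,B,I)=\lambda\tau+O(K).
\end{equation}
At most $(2s)^{r-1}$ tuples of $r$ elements of $S\cup(-S)$ have sum zero. So the cumulants of order $r\ge2$ satisfy
\begin{equation}\label{K2}
|\kappa(B,\dots,B)|+|\kappa(B,\dots,B,I)|\le(2r)^{Cr}K^{r/2-1}.
\end{equation}

(b) We now compute the correlation of $\cos B$ with $I$. Let $m=\lceil(\log K)^2\rceil$ and
$$\Phi(\zeta)=\sum_{r=2}^{2m}\kappa(\underbrace{B,\dots,B}_r)\frac{\zeta^r}{r!},\qquad\Psi(\zeta)=\sum_{r=1}^{2m}\kappa(\underbrace{B,\dots,B}_r,I)\frac{\zeta^r}{r!}.$$
For $4\le r\le2m+1$ and small $K$, the right side of \eqref{K2} is at most $((4m+2)^CK^{1/4})^r\le K^{r/5}$. Together with \eqref{K1}, this gives
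$$\Phi(\zeta)=\tfrac12\zeta^2+O(K^{1/2}),\qquad\Psi(\zeta)=\tfrac12\lambda\tau\zeta^2+O(K^{4/5}),\qquad|\zeta|\le3.$$
For $r\le2m$, the numbers $\<B^r\>/r!$ and $\<B^rI\>/r!$ are the $r$-th Taylor coefficients of $\e^\Phi$ and $\Psi\e^\Phi$. By Cauchy's estimate, the $r$-th coefficient of either function is $O(3^{-r})$ for every $r$.

Replace $\cos x$ by its Taylor polynomial of degree less than $m$. The remainder is at most $|x|^m/m!$. By the spectral theorem, the resulting error in $((\cos B)\Omega,I\Omega)$ is at most
$$\frac{\<B^{2m}\>^{1/2}}{m!}\|I\Omega\|\le C\,\frac{\sqrt{(2m)!}}{3^m\,m!}\le C\Big(\frac23\Big)^m=O(K).$$
The polynomial contributes $\frac12\sum_\pm(\Psi\e^\Phi)(\pm\i)+O(3^{-m})$. Therefore
\begin{equation}\label{ED}
\big((\cos B)\Omega,\L X\big)=-\frac{K\lambda\tau}{2\sqrt\e}+O(K^{9/5}).
\end{equation}

(c) By \eqref{CL} and Proposition \ref{P3}, the norms of $\L\fa_{\pm k}\Omega$ and $[H,\fa_{\pm k}]\Omega$ are at most $CK$ for $k\in\K$. The same holds for $\L X$, $\L B\Omega$ and $[H,B]\Omega$. Since $\fa_{-k}=\fa_k^*$,
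$$|\Gamma_L(k)-\Gamma_L(-k)|\le\sum_{l,l'}|(\fa_k)_{ll'}|^2\,|E_l-E_{l'}-ck|\,|\Omega_l^2-\Omega_{l'}^2|\le CK^2.$$
In the last step we used $|\Omega_l^2-\Omega_{l'}^2|\le\beta|E_l-E_{l'}|(\Omega_l^2+\Omega_{l'}^2)$ and the Cauchy--Schwarz inequality. The vectors $\fa_k\Omega$ lie in different eigenspaces of $[G,\cdot]$, which commutes with $\L$. Hence $\EE(X)=\bar\Gamma$ and $\EE(B\Omega)\le\bar\Gamma+CK^2$. Proposition \ref{P1} and \eqref{ED} now give
$$\frac{K|\lambda|\tau}{2\sqrt\e}\le\bar\Gamma+CK\bar\Gamma^{1/2}+CK^{9/5}.$$
If $\bar\Gamma\le|\lambda|K^{3/2}$, the last two terms are $O(K^{7/4})$ and the assertion follows. Otherwise it holds because $\tau\le\sqrt K$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Let $m=|\K|$, so that $m/L\to K/(2\pi)$ as $L\to\infty$.

(1) Take $S=\K$. Then $r_S(2\pi j/L)=2m-j-1$, and so
$$\frac{\sum_{k\in S}k\,r_S(k)}{m^{3/2}L^{1/2}}\to\frac{2K^{3/2}}{3\sqrt{2\pi}}.$$
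Theorem \ref{T3} gives the lower bound $(12\sqrt{\pi\e})^{-1}|\Lambda|\sqrt{T/\rho}\,K^{3/2}-CK^{7/4}$. Since $12\sqrt{\pi\e}<36$, (1) follows.

(2) Let $S$ be the set of $k\in\K$ for which \eqref{PW} fails. Suppose that $|S|>(1-\alpha)m$ for arbitrarily large $L$. Let $k_j$ be the $j$-th smallest element of $S$. Each of the sets $S$ and $k_j-S$ has $j-1$ elements among the at most $m-1$ wave numbers in $(0,k_j)$. Hence $r_S(k_j)\ge2j-1-m$. For $j>m/2$ we also have $k_j\ge\pi m/L$. Summing over these $j$ and using $|S|\le m$, we obtain
$$\frac{\sum_{k\in S}k\,r_S(k)}{|S|^{3/2}L^{1/2}}\ge(1-o(1))\,\frac K2\Big(\frac12-\alpha\Big)^2\sqrt{\frac K{2\pi}}.$$
By Theorem \ref{T3}, the mean of $\Gamma_L$ over $S$ is at least
$$(1-o(1))\frac{(1-2\alpha)^2}{64\sqrt{\pi\e}}\,|\Lambda|\sqrt{\frac T\rho}\,K^{3/2}-CK^{7/4}.$$
As $64\sqrt{\pi\e}<200$, this contradicts the definition of $S$ when $K$ is small. \qed

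\subsection{Proof of Corollary \ref{C1}}

By \eqref{DF}, $\Gamma_L(k)=\frac2\pi\int_0^\infty k^2D_L(k,t)\,t^{-1}\d t$. For small $K$, large $L$ and $k\in\K$, Propositions \ref{P3} and \ref{P4} give
\begin{equation}\label{DB}
0\le k^2tD_L(k,t)\le3\wedge(CK^2t^2).
\end{equation}

\begin{proof}[Proof of $(1)$]
The hypothesis and \eqref{DB} yield $\Gamma_L(k)\le CK^2+CK^{\mathfrak z}\log K^{-1}$ for $k\in\K$. By Theorem \ref{T1}(1), this forces $\mathfrak z\le\frac32$.
\end{proof}

\begin{proof}[Proof of $(2)$]
Let $a$ be any number larger than the left side. Apply Fatou's lemma for upper limits, with the majorant given by \eqref{DB}. We get
$$\limsup_{L\to\infty}\max_{k\in\K}\Gamma_L(k)\le C_aK^2+\frac2\pi\int_0^\infty\frac{3\wedge(aK^2t^{4/3})}{t^2}\,\d t=C_aK^2+\frac{24}\pi\Big(\frac a3\Big)^{3/4}K^{3/2}.$$
Compare with Theorem \ref{T1}(1) and let $K\to0$. Then $a\ge3(\pi/864)^{4/3}(\Lambda^2T/\rho)^{2/3}$, and the numerical factor exceeds $10^{-3}$.
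\end{proof}

\subsection{Proof of Theorem \ref{T2}}

(a) Take $b=1$, so that $f=\beta P$. By Proposition \ref{P2}(2), $P$ exists and $f$ is continuous on $(0,\infty)\times[0,\infty)$. Fix $(\beta_0,z_0)$ in this set and put $f_0=f(\beta_0,z_0)$.

The trace $Z(m)$ is holomorphic for ${\rm Re}\,\beta>0$ and $z\in\mathbb C$, and is bounded by its value at $({\rm Re}\,\beta,|z|)$. By \eqref{RN}, $Z^\circ(m)$ is holomorphic as well, and $|Z^\circ(m)|\le\e^{Cm}$ locally uniformly. For real $\beta$, $Z^\circ(m)$ is a power series in $z$ with non-negative coefficients. So by Proposition \ref{P2}(1) there is $\eta>0$ such that
$$|Z^\circ(m)|\le C\e^{(f_0-\gamma/2)m},\qquad\beta\in(\beta_0-\eta,\beta_0+\eta),\ |z|\le z_0+\eta.$$
Apply the two-constants theorem in the variable $\beta$ on both half discs over this interval. It yields $|Z^\circ(m)|\le C\e^{(f_0-\gamma/4)m}$ in a complex neighbourhood of $(\beta_0,z_0)$ which does not depend on $m$. Thus the left side of
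\begin{equation}\label{IF}
\sum_{m\ge1}Z^\circ(m)\e^{-fm}=1
\end{equation}
is holomorphic in $(\beta,z,f)$ near $(\beta_0,z_0,f_0)$. Its derivative in $f$ at this point is negative. By the implicit function theorem, $f$ is analytic.

(b) Differentiating \eqref{IF} at $z=0$ gives $\partial_zf=\sum_m\partial_zZ^\circ(m)$. This is the mass of single Brownian loops whose leftmost cell is cell $1$, that is, the mass of loops per unit length. Hence
$$f=z(2\pi\beta)^{-1/2}+O(z^2).$$
Therefore $z^{-1}{\rm Hess}\,f$ is analytic up to $z=0$, where its determinant equals $(4\pi\beta^3)^{-1}$. In the coordinates $(\log z,-\beta)$, the vector field $\rho\,\partial$ has components $({\rm Hess}\,f)^{-1}(\rho,\vv+P)$. These are analytic at $z=0$. So $c^2$ and $\Lambda=1+\rho\,\partial(c^2)/(2c^2)$ extend analytically to $z=0$, with the values computed from the leading term of $f$. For that term $P=2\vv$ and $c^2=6\vv/\rho$, which gives $\Lambda=2$.

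Now fix $\beta$. The function $\det{\rm Hess}\,f$ is analytic in $z\in[0,\infty)$, and $\Lambda$ is a quotient of such functions. Neither vanishes identically. Thus each has finitely many zeros in any bounded interval of $z$, and the proof is complete. \qed

\end{document}
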